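\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bk}{\Bbbk}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ini}{in}

\title[Finite level minimizers and properness]
{Finite level minimizers and properness of K-moduli spaces}
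\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Blum, Liu, Xu and Zhuang proved that a K-unstable special fiber of a family
of log Fano pairs over a DVR can be improved, as long as it is less stable
than the generic fiber, by means of a divisor computing a relative stability
threshold. We give a short proof of their theorem that does not use higher
rank finite generation. We minimize over basis type divisors of a fixed degree
$m$, show that the resulting special fibers are $\epsilon$-lc for an
$\epsilon$ independent of $m$, and deduce that a single divisor is a minimizer
for infinitely many $m$. The properness of K-moduli spaces follows.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

K-polystable log Fano pairs with given numerical invariants are the points of
a projective good moduli space, the K-moduli space; see \cite{Xu25}. The
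hardest step in its construction was properness, which comes down to the
following statement. (All DVRs in this paper contain $\bQ$.)

\begin{thm}[\cite{LXZ22}]\label{t:proper}
A K-semistable log Fano pair over the fraction field of a DVR becomes, after
an extension of the DVR, the generic fiber of a family of K-semistable log
Fano pairs.
\end{thm}

Li and Xu \cite{LX14} showed that some family of log Fano pairs with the given
generic fiber exists. The problem is to improve its special fiber.

\subsection{Properness via finite generation}
The first algebraic proof of Theorem \ref{t:proper} builds a
$\Theta$-stratification on the stack of log Fano pairs \cite{BHLLX21,LXZ22}
and applies semistable reduction for stacks \cite{AHLH23}. A second proof, by
Blum, Liu, Xu and Zhuang \cite{BLXZ25}, uses birational geometry only. Both
begin with a quasi-monomial valuation minimizing a functional. To replace it
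by a divisor, both use the higher rank finite generation theorem
\cite{LXZ22,XZ25}. See \cite{XZ26,Qi26} for recent accounts, including the
newer proof of that theorem by Z.~Chen.

\subsection{Finite level approach to properness}
Let $(X,B)\to C$ be a family of log Fano pairs over the spectrum of a DVR with
fraction field $K$. The relative stability threshold of \cite{BLXZ25} is
\[
\delta_t(X,B):=\inf_v\frac{A_{X,B+(1-t)X_0}(v)}{S(v)}\qquad(t\ge0).
\]
Here $v$ ranges over the valuations on $X$ of finite log discrepancy, and
$S(v)=\lim_m S_m(v)$, where $S_m(v)$ is the largest value of $v$ on a relative
$m$-basis type divisor (Section \ref{ss:threshold}). We prove the following
result. Its last sentence is the main theorem of that paper
\cite[Theorem 1.2]{BLXZ25}, where $t$ is also assumed rational.

\begin{thm}\label{t:main}
Let $(X,B)\to C$ be a family of log Fano pairs over the spectrum of a DVR with
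fraction field $K$ and algebraically closed residue field. Put
$\delta^*:=\min\{1,\delta(X_K,B_K)\}$, and let $t>0$ be a real number with
$\delta_t(X,B)<\delta^*$.
\begin{enumerate}
\item Some divisorial valuation computes $\delta_t(X,B)$.
\item For every divisorial valuation $\ord_E$ computing $\delta_t(X,B)$, there
are a dominant morphism $C'\to C$ of spectra of DVRs and a family of log Fano
pairs $(X',B')\to C'$ with generic fiber $(X_K,B_K)\times_KK(C')$, such that
$\ord_{X'_0}$ restricts to $\ord_E$ on $K(X)$ and
\[
\delta(X'_0,B'_0)\ \ge\ \delta_t(X,B)\ >\ \delta(X_0,B_0).
\]
\end{enumerate}
If $\delta(X_0,B_0)<\delta^*$, then (1) and (2) hold for all sufficiently
small $t>0$.
\end{thm}

We also recover \cite[Corollary 1.3]{BLXZ25}, which contains Theorem
\ref{t:proper}. One replacement of the special fiber is enough for this.

\begin{cor}\label{c:main}
A log Fano pair $(X_K,B_K)$ over the fraction field of a DVR becomes, after an
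extension of the DVR, the generic fiber of a family of log Fano pairs
$(X',B')$ with $\min\{1,\delta(X'_0,B'_0)\}=\min\{1,\delta(X_K,B_K)\}$.
\end{cor}

\subsection{Outline of the proof}
Write $A:=A_{X,B+X_0}$ and fix $0<\delta<\delta^*$. On the set of divisorial
valuations with $v(X_0)=1$ we consider
\[
F_m:=A-\delta S_m\qquad\text{and}\qquad F:=A-\delta S.
\]
For $\delta=\delta_t(X,B)$, Theorem \ref{t:main} is a statement about the
minimizers of $F$. We find them without taking any limit of valuations.

\subsubsection{Finite level minimizer}
Minimizing $F_m$ is equivalent to minimizing a function on the space of norms
on one finite dimensional vector space. This function is convex. Hence $F_m$
has a minimum, and the minimum does not drop after base change.

\subsubsection{Family induced by a minimizer}
A minimizer $v$ of $F_m$ or of $F$ is the special fiber of a model $X'$. A
direct computation gives
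\[
A_{X',B'+X'_0}(w)-\delta\,w(D')\ \ge\ F_m(w)-F_m(v)
\]
for each $m$-basis type divisor $D'$ on $X'$. If $v$ minimizes $F$, this yields
$\delta(X'_0,B'_0)\ge\delta$. If $v$ minimizes $F_m$, a count of monomials
shows that $(X'_0,B'_0)$ is $\epsilon$-lc, with $\epsilon$ \emph{independent
of $m$}. This is the key point.

\subsubsection{Divisorial minimizer}
By Birkar's theorem these special fibers are bounded, so the minimizers of all
the $F_m$ are given by weight vectors in one fixed projective embedding. The
weights can be moved to have bounded denominators. By the pigeonhole
principle, one valuation minimizes $F_m$ for infinitely many $m$. It therefore
minimizes $F$.

\medskip

Compared with \cite{BLXZ25}, we do not need generic limits, uniform Fujita
approximation, quasi-monomial minimizers, special complements, higher rank
finite generation, or the convergence estimates for pairs of filtrations. We
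use two things that are absent from the proof of Theorem \ref{t:main} given
there. One is the metric geometry of the space of norms. The other is the
boundedness of $\epsilon$-lc Fano varieties \cite{Bir21}.

\subsection{Relation to earlier work}
The invariant $\delta_t$, relative basis type divisors, and the plan of
replacing $X_0$ by a minimizer are due to \cite{BLXZ25}. So is the substance
of Lemma \ref{l:threshold}, which we reprove. The introduction of that paper
also explains why a divisor computing the finite level threshold gives a lower
bound for $\delta_m(X'_0,B'_0)$. Proposition \ref{p:compare} is a quantitative
form of that observation; compare also \cite{BX19,BLZ22}.

Divisors computing $\delta_m$ were combined with bounded complements in
\cite{BLX22,LXZ22}. The proof of Theorem \ref{t:family}(2) is a finite level
version of Jiang's idea \cite{Jia20} that lower bounds on the volume and the
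$\alpha$-invariant bound the singularities.

The function on norms is a non-Archimedean version of the quantized Ding
functional, related to $\delta_m$ in \cite{RTZ21}. Its convexity is the
analogue over a DVR of results in \cite{Ber15,XZ21,BLXZ23}. Our proof combines
Koll\'ar--Shokurov connectedness, used for equivariance questions in
\cite{Zhu21}, with the connectedness argument familiar from minimax theorems.
Deducing descent from convexity goes back to Kempf \cite{Kem78}. For
semistable reduction in GIT through buildings see \cite{SW25,GO26}, and for
minimizing properties of models with semistable special fiber see
\cite{Hat22,Fre26}. Section \ref{ss:denominators} uses the idea of the
Gr\"obner complex \cite[Chapter 2]{MS15}.

\medskip

\noindent{\bf Structure of the Paper.}
Section \ref{s:prelim} fixes notation and states the results we quote.
Sections \ref{s:finite}, \ref{s:family} and \ref{s:divisorial} carry out the
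three steps above. The main results are deduced in Section \ref{ss:proofs}.

\section{Preliminaries}\label{s:prelim}

\subsection*{Notation and conventions}
Let $\cO$ be a DVR with uniformizer $\pi$, fraction field $K$ and
algebraically closed residue field $\bk$, and let $C=\Spec\cO$. We follow
\cite{KM98,Kol13,Xu25}. Since $\cO$ is excellent, log resolutions and
Kawamata--Viehweg vanishing \cite{Mur21} are available over $C$. Hence so are
inversion of adjunction and normality of plt centers, with their usual proofs
\cite[Section 5.4]{KM98}, \cite[Theorem 4.9]{Kol13}.

A \emph{family of log Fano pairs} $(X,B)\to C$ is a flat projective morphism
with geometrically connected fibers and a $\bQ$-divisor $B\ge0$, such that
$(X,B+X_0)$ is plt and $L:=-K_X-B$ is ample. We fix one, of relative dimension
$n\ge1$, and an integer $r>0$ such that $rL$ is Cartier and very ample. For
$m\in r\bN$ put
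\[
\cR_m:=H^0(X,mL),\qquad V_m:=\cR_m\otimes K,\qquad N_m:=\dim V_m.
\]
By vanishing, $\cR_m/\pi\cR_m=H^0(X_0,mL|_{X_0})$, and $N_m$ is a polynomial
in $m$ with leading term $(L_K^n)m^n/n!$. An element of a free $\cO$-module is
\emph{primitive} if it is nonzero modulo $\pi$. We write $A:=A_{X,B+X_0}$ and
\[
\cV:=\{\text{divisorial valuations $v$ on $X$ with } v(\pi)=1\}.
\]
A quotient with denominator zero is read as $+\infty$.

\subsection{Quoted results}\label{ss:quoted}
\begin{enumerate}
\item[(Q1)] \cite{BCHM10}, \cite[Theorem B]{LM22}. Let $(Y,\Theta)$ be a klt
pair, projective over $C$, and $M$ a nef and big $\bQ$-Cartier $\bQ$-divisor.
Then a multiple of $K_Y+\Theta+M$ has finitely generated section ring.

\item[(Q2)] \cite[Theorem 1.1]{Bir21}. Fix $n$, $r$, $\epsilon>0$ and a volume.
The $n$-dimensional $\epsilon$-lc log Fano pairs $(Z,B_Z)$ over $\bk$ of that
volume with $rB_Z$ integral are bounded. So there are $\ell\in r\bN$ and $e$
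such that, for all of them, $-\ell(K_Z+B_Z)$ is Cartier and very ample, and
its section ring is generated in degree one with relations of degree at most
$e$. (For the bound on the Cartier index, apply \cite[Lemma 2.24]{Bir19} to
small $\bQ$-factorializations.)

\item[(Q3)] \cite{FO18,BJ20}; see also \cite[Chapter 3]{Xu25}. Let $(Z,B_Z)$ be
a log Fano pair over an algebraically closed field. There is $\alpha>0$ such
that $(Z,B_Z+\alpha D)$ is klt for all $0\le D\sim_\bQ-K_Z-B_Z$. The infimum
$\delta_m(Z,B_Z)$ of the log canonical thresholds of $m$-basis type divisors
tends to $\delta(Z,B_Z)$. For linearly bounded nonnegative filtrations $\cF$
of the section ring, $S_m(\cF)\to S(\cF)$, and $S_m(\cF)\le(1+o(1))S(\cF)$
uniformly in $\cF$.

\item[(Q4)] \cite{Zhu21}, \cite[Proposition 4.15]{CP21}. The invariant
$\min\{1,\delta\}$ of a log Fano pair is unchanged by extension of the ground
field.

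\item[(Q5)] \cite[Theorem 4]{KnM76}. Let $(X^1,H_1)$ and $(X^2,H_2)$ be flat
projective models over a DVR of the same $n$-dimensional polarized variety,
with $H_i$ very ample. Assume that $jH_i$ has no higher cohomology for
$j\ge0$. Then the valuation of the determinant of a basis of $H^0(X^1,jH_1)$
with respect to a basis of $H^0(X^2,jH_2)$ is a polynomial in $j\ge0$ of
degree at most $n+1$. Indeed, the Knudsen--Mumford expansion of
$\det H^0(jH_i)$ is functorial and commutes with base change.

\item[(Q6)] \cite[Theorem 1.1]{CL10}. In a complete CAT(0) space of finite
dimension, if a nested family of nonempty closed convex sets has empty
intersection, then each of the sets contains a geodesic ray.
\end{enumerate}

\subsection{Relative stability threshold}\label{ss:threshold}
An \emph{$m$-basis type divisor} on $X$ is a divisor
$D=\frac1{mN_m}\sum\dv(s_i)$, where $(s_i)$ is an $\cO$-basis of $\cR_m$. For a
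valuation $v$ on $X$ with $A(v)<\infty$, put $S_m(v):=\max_Dv(D)$.

Sections form a basis of $\cR_m$ exactly when their restrictions to $X_0$ form
a basis. So $S_m(v)$ is the invariant $S_m$ of the filtration of the section
ring of $X_0$ by the images of $\{s\in\cR_m\mid v(s)\ge\lambda\}$, which is
the definition in \cite{BLXZ25}. By (Q3) and inversion of adjunction, there is
$\alpha>0$ such that
\begin{equation}\label{e:alpha}
v(s)\le mA(v)/\alpha\qquad\text{for all $v$, all $m$ and all primitive }
s\in\cR_m.
\end{equation}
So this filtration is linearly bounded, and $S(v):=\lim S_m(v)$ exists. We
write $\delta_t:=\delta_t(X,B)$.

\begin{lem}\label{l:vertical}
Let $D\ge0$ be an $\bR$-Cartier $\bR$-divisor on $X$. If $(X_K,B_K+D_K)$ is lc,
then $A(v)-v(D)$ has a minimum $c$ on $\cV$, and $A(v)-v(D)\ge c\,v(\pi)$ for
every valuation $v$ on $X$. Otherwise $A(v)-v(D)$ is unbounded below on $\cV$.
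\end{lem}

\begin{proof}
Take a log resolution of $(X,B+X_0+D)$. In the first case, let $c$ be the
minimum over the components of its special fiber. Then $(X,B+D+(1+c)X_0)$ is
sub-lc. In the second case, a horizontal divisor of negative log discrepancy
meets a vertical divisor. Take monomial valuations for these two with large
weight on the former.
\end{proof}

\begin{lem}\label{l:threshold}
For $t\ge0$ we have $\delta_t=\inf_{v\in\cV}\frac{A(v)+t}{S(v)}$. Moreover
$\lim_{t\to0^+}\delta_t=\delta_0=\delta(X_0,B_0)$.
\end{lem}

\begin{proof}
By Lemma \ref{l:vertical}, the equality
\[
\inf_v\frac{A(v)+tv(\pi)}{S_m(v)}=\inf_D\lct(X,B+(1-t)X_0;D),
\]
with $D$ of $m$-basis type, holds whether $v$ ranges over $\cV$ or over all
valuations with $A(v)<\infty$. In either case, (Q3) shows that the left side
tends to the same infimum with $S$ in place of $S_m$. For $t=0$ the right side
is $\delta_m(X_0,B_0)$, by inversion of adjunction. Finally, $\delta_t$ is an
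infimum of continuous nondecreasing functions of $t$, so it is right
continuous.
\end{proof}

\subsection{Base change}\label{ss:basechange}
The morphism $X\otimes\widehat\cO\to X$ is regular, and is an isomorphism modulo
each power of $\pi$. Every divisor over the special fiber is reached by
repeatedly blowing up its center \cite[Lemma 2.45]{KM98}. So completing $\cO$
does not change $\cV$, the value groups of its elements, or the function $A$
on it. It does not change $S_m$ on $\cV$, because $\cR_m$ is dense in its
completion. By Lemma \ref{l:threshold} and (Q4), it does not change $\delta_t$
or $\delta^*$.

\emph{From here until Section \ref{ss:proofs} we assume $\cO=\bk[\![\pi]\!]$.}

Let $\cO_d:=\bk[\![\pi^{1/d}]\!]$, with fraction field $K_d$ and valuation
normalized by $\ord\pi=1$. The base change of $(X,B)$ to $\cO_d$ is a family
of log Fano pairs. Let $\cV_d$ be its set of divisorial valuations with
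$v(\pi)=1$, and define $A$, $S_m$ and $S$ on $\cV_d$ using this family.
Restriction is a surjection $\cV_d\to\cV$. If $v'$ restricts to $v$, then
\begin{equation}\label{e:basechange}
A(v')=A(v)\qquad\text{and}\qquad S_m(v')\ge S_m(v),
\end{equation}
by the Hurwitz formula and because an $\cO$-basis gives an $\cO_d$-basis. If
$v$ has value group $\frac1d\bZ$, then so does $v'$: since $\pi$ is a unit
times a $d$-th power in the valuation ring of $v$, adjoining $\pi^{1/d}$ is
unramified.

\subsection{Norms}\label{ss:norms}
A \emph{norm} on $V_m$ is a function $\chi\colon V_m\to\bR\cup\{\infty\}$,
infinite only at $0$, with $\chi(cs)=\ord c+\chi(s)$ and
$\chi(s+s')\ge\min\{\chi(s),\chi(s')\}$. Each $v\in\cV$ gives a norm, and so
does each lattice. A basis $(s_i)$ is \emph{orthogonal} for $\chi$ if
$\chi(\sum c_is_i)=\min\chi(c_is_i)$ for all $c_i\in K$. We write $\det(s_i)$
for its determinant with respect to a basis of $\cR_m$. We use the following
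standard facts, over $K$ and over $K_d$; see \cite[Sections 1--3]{BE21},
\cite{Par00} and \cite[Chapter 11]{AB08}.

\begin{enumerate}
\item[(N1)] Any two norms have a common orthogonal basis. In particular, every
norm has an orthogonal basis that is an $\cO$-basis of $\cR_m$.
\item[(N2)] The number $\sum\chi(s_i)-\ord\det(s_i)$ is maximal exactly when
$(s_i)$ is orthogonal for $\chi$. We call the maximum $\deg\chi$. By (N1),
$\deg v=mN_mS_m(v)$ for $v\in\cV$.
\item[(N3)] The norms of degree zero form the Bruhat--Tits building $\cN$ of
$\mathrm{SL}(V_m)$, a complete CAT(0) space of finite dimension. Those for
which a given basis $(s_i)$ is orthogonal form an \emph{apartment}, embedded
isometrically as a hyperplane in $\bR^{N_m}$ by $\chi\mapsto(\chi(s_i))$. Every
geodesic segment lies in an apartment. Since $K$ is complete, so does every
geodesic ray.
\end{enumerate}

\begin{lem}\label{l:descent}
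A Galois invariant norm $\chi$ on $V_m\otimes K_d$ has an orthogonal basis that
is an $\cO$-basis of $\cR_m$.
\end{lem}

\begin{proof}
The projections onto the eigenspaces $\pi^{j/d}V_m$, $0\le j<d$, are
$\bk$-linear combinations of Galois automorphisms. Hence
$\chi(\sum\pi^{j/d}f_j)=\min(j/d+\chi(f_j))$ for $f_j\in V_m$. So a basis that
is orthogonal for $\chi|_{V_m}$ is orthogonal for $\chi$. Now apply (N1).
\end{proof}

\section{Finite level minimizer}\label{s:finite}

Fix a real number $0<\delta<\delta^*$, and put $F_m:=A-\delta S_m$ and
$F:=A-\delta S$. Call $m\in r\bN$ \emph{admissible} if
$\delta<\delta_m(X_{\overline K},B_{\overline K})$. This implies that
$(X,B+\delta D)$ has klt generic fiber whenever $D$ is formed from a basis of
some $V_m\otimes K_d$. By (Q3) and (Q4), all large $m$ are admissible.

\begin{thm}\label{t:finite}
If $m$ is admissible, then $F_m$ has a minimum $\mu_m$ on $\cV$, and $\mu_m$ is
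also the minimum of $F_m$ on $\cV_d$ for every $d$.
\end{thm}

\subsection{Convexity}
For a norm $\chi$ on $V_m$ put
\[
\bL(\chi):=\inf_{v\in\cV}\Big(A(v)+\frac\delta m\sup_{s\ne0}
\big(\chi(s)-v(s)\big)\Big).
\]
If $(s_i)$ is orthogonal for $\chi$ and $a_i=\chi(s_i)$, this equals
\[
\bL(a):=\inf_{v\in\cV}\Big(A(v)+\frac\delta m\max_i\big(a_i-v(s_i)\big)\Big).
\]
Since $mL$ is globally generated, $\min_iv(s_i)$ is bounded on $\cV$. So
$\bL(a)$ is finite, $\frac\delta m$-Lipschitz in $a$, and continuous in
$\delta$.

\begin{prop}\label{p:convex}
For every basis $(s_i)$ of $V_m$, the function $\bL(a)$ is convex on
$\bR^{N_m}$.
\end{prop}

\begin{proof}
By continuity we may assume $\delta\in\bQ$. Adding $c$ to all the $a_i$ adds
$\delta c/m$ to $\bL(a)$. So it is enough to show that $\bL(p)\le0$ whenever
$p,q\in\bQ^{N_m}$ satisfy $\bL(p+q)<0$ and $\bL(p-q)<0$.

Put $D_i:=\frac1m(\dv(s_i)-p_iX_0)\sim_\bQ L$. By assumption there are
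$v_+,v_-\in\cV$ with
\begin{equation}\label{e:vpm}
A(v_\pm)\le\delta v_\pm(D_i)\mp\delta q_i/m\qquad\text{for all }i.
\end{equation}
We will find a divisorial valuation $v$ with $A(v)\le\delta v(D_i)$ for all
$i$. Such a $v$ has $v(\pi)>0$, since otherwise $\min_iv(D_i)=0<A(v)$. After
rescaling, it shows that $\bL(p)\le0$.

If $q\ge0$ or $q\le0$, then $v_+$ or $v_-$ will do. Otherwise, let $\cD$
consist of the divisors $D_i$ with $q_i=0$ and of the convex combinations
\[
\frac{q_iD_j-q_jD_i}{q_i-q_j}\qquad\text{with } q_i>0>q_j.
\]
By \eqref{e:vpm}, $A(v_\pm)\le\delta v_\pm(D)$ for all $D\in\cD$.

Choose a log resolution $g\colon Y\to X$ of $X$, $B$, $X_0$ and the $D_i$ on
which $v_\pm$ appear as divisors, and such that
$\sum_{D\in\cD}\cO_X(-kD)\cdot\cO_Y=\cO_Y(-kG)$ for a $\bQ$-divisor $G$ and a
sufficiently divisible $k$. Then $v(G)=\min_{D\in\cD}v(D)$ for all $v$, and
$g^*L-G$ is semiample. Write
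\[
K_Y+\Gamma=g^*(K_X+B+X_0)+\delta G,\qquad \lfloor\Gamma\rfloor=T-P,
\]
where $T,P\ge0$ have no common component. The components of $T$ are the prime
divisors on $Y$ whose valuations satisfy $A(v)\le\delta v(G)$. They include
$v_+$ and $v_-$.

We claim that $T$ is connected. The divisor
$-(K_Y+\Gamma)\sim_\bQ(1-\delta)g^*L+\delta(g^*L-G)$ is nef and big, so
$H^1(Y,P-T)=0$ and $H^0(Y,P)\to H^0(T,\cO_T(P))$ is onto. The horizontal part
of $P$ is exceptional, so $H^0(Y,P)$ is a free $\cO$-module of rank one. Hence
$H^0(T,\cO_T(P))$ is cyclic, and so indecomposable. Each connected component
of $T$ contributes a nonzero summand, which proves the claim.

Join $v_+$ to $v_-$ by a chain of components of $T$. The monomial valuations
for consecutive components form a path $\gamma$. On it $A(v)\le\delta v(G)$,
since both sides are linear on each edge. Consider the closed subsets
\[
\gamma_\pm:=\{v\in\gamma\mid A(v)\le\delta v(D_i)\text{ for all $i$ with }
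\pm q_i\ge0\}.
\]
By \eqref{e:vpm}, each contains an endpoint. They cover $\gamma$: a point
outside both would violate the inequality for some $i$ with $q_i\ge0$ and some
$j$ with $q_j\le0$, and hence for some member of $\cD$. So
$\gamma_+\cap\gamma_-\ne\emptyset$. On each edge this intersection is defined
by rational linear inequalities, so it contains a divisorial valuation.
\end{proof}

\subsection{Existence of a minimizer}

\begin{proof}[Proof of Theorem \ref{t:finite}]
Fix $d$. We work on the building $\cN$ of $V_m\otimes K_d$, with $\bL$ defined
using $\cV_d$. By (N3) and Proposition \ref{p:convex} over $K_d$, the function
$\bL$ is continuous and convex on $\cN$.

We first show that $\bL$ tends to $+\infty$ at infinity in each apartment. Let
$(s_i)$ be a basis. As $m$ is admissible, there is $\eta>0$ such that adding
\[
\frac\delta m\Big(\frac{1-\eta}{N_m}\sum_i\dv(s_i)+\eta\dv(s_j)\Big)
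\]
to $B$ gives a klt generic fiber for every $j$. A maximum is at least any
weighted average, and $\sum a_i$ is constant on the apartment. So Lemma
\ref{l:vertical} gives $\bL(a)\ge\frac{\delta\eta}m\max_ja_j-c$ on the
apartment, for a constant $c$.

By (N3), no sublevel set of $\bL$ contains a geodesic ray. By (Q6), $\bL$
therefore attains its infimum. The set of minimizers is closed, convex and
Galois invariant. Its unique point $\chi$ nearest to the norm of the lattice
$\cR_m\otimes\cO_d$ is Galois invariant. By Lemma \ref{l:descent}, some
$\cO$-basis $(s_i)$ of $\cR_m$ is orthogonal for $\chi$, and
$\sum\chi(s_i)=\deg\chi=0$. Let $D$ be its basis type divisor, and let
$v\in\cV$ minimize $A(v)-\delta v(D)$ (Lemma \ref{l:vertical}). Bounding the
maximum by the average and using \eqref{e:basechange}, we get
\[
\bL(\chi)\ge A(v)-\delta v(D)\ge F_m(v).
\]
On the other hand, for any $w\in\cV_d$ the norm $w-mS_m(w)$ has degree zero, so
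\[
F_m(w)\ge\bL(w-mS_m(w))\ge\bL(\chi)\ge F_m(v).
\]
Together with \eqref{e:basechange}, this shows that $F_m(v)$ is the minimum of
$F_m$ on both $\cV$ and $\cV_d$.
\end{proof}

\section{Log Fano family induced by a minimizer}\label{s:family}

\subsection{Setup and main result}

\begin{setup}\label{setup}
Let $v=\ord_E\in\cV$ have value group $\bZ$, and assume that
$F_m(v)<\mu_m+1$ for some admissible $m$. Put
\[
\cR'_j:=\{s\in V_j\mid v(s)\ge0\},\qquad
\cR':=\bigoplus_{j\in r\bN}\cR'_j,\qquad X':=\Proj\cR'.
\]
The generic fiber of $X'$ is $X_K$. Let $B'$ be the closure of $B_K$, and let
$Z:=X'_0$.
\end{setup}

\begin{thm}\label{t:family}
There are $\epsilon>0$ and $m_0$, depending only on $n$, $\delta$ and the
sequence $(N_j)$, such that the following hold in Setup \ref{setup}.
\begin{enumerate}
\item If $v$ minimizes $F$ on $\cV$, then $(X',B')\to C$ is a family of log
Fano pairs and $\delta(Z,B'|_Z)\ge\delta$.
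\item If $F_m(v)=\mu_m$ and $m\ge m_0$, then $(X',B')\to C$ is a family of log
Fano pairs and $(Z,B'|_Z)$ is $\epsilon$-lc.
\end{enumerate}
\end{thm}

We will apply the theorem over $\cO_d$ to $dv'$, where $v'\in\cV_d$ has value
group $\frac1d\bZ$. By Theorem \ref{t:finite}, the assumption in Setup
\ref{setup} then reads $F_m(v')<\mu_m+\frac1d$. The constants $\epsilon$ and
$m_0$ do not depend on $d$.

\subsection{Birational model}

\begin{prop}\label{p:model}
The scheme $X'$ is normal and projective over $C$, the fiber $Z$ is integral,
$\ord_Z=v$, and $L':=-K_{X'}-B'$ is $\bQ$-Cartier and ample. Moreover
$\cR'\cong\bigoplus_{j\in r\bN}H^0(X',jL')$.
\end{prop}

\begin{proof}
Choose an $m$-basis type divisor $D$ with $v(D)=S_m(v)$, and a number $c$ with
$F_m(v)-1<c<\mu_m$. On a log resolution $g\colon Y\to X$ containing $E$, write
\[
K_Y+\Gamma=g^*(K_X+B+(1+c)X_0+\delta D).
\]
All coefficients of $\Gamma$ are less than $1$: the horizontal ones because
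$m$ is admissible, and the vertical ones because $c<\mu_m$. The coefficient of
$E$ is $1+c-F_m(v)>0$. These conditions are open, so for this proof we may
perturb $c$ and $\delta$ to rational numbers.

Choose a $\bQ$-divisor $P\ge0$ such that $\Gamma+P$ has coefficients in
$[0,1)$, and whose components are exactly the horizontal exceptional divisors
and the vertical divisors other than $E$. For rational $\eta>0$,
\[
\eta g^*L+P\sim_\bQ K_Y+(\Gamma+P)+(1-\delta+\eta)g^*L.
\]
By (Q1), a multiple of $g^*L+P/\eta$ has finitely generated section ring. For
sufficiently divisible $j$ we have $H^0(Y,j(g^*L+P/\eta))\subseteq\cR'_j$.
Conversely, a nonzero element of $\cR'_j$ has the form $\pi^{-i}s$ with
$s\in\cR_j$ primitive, and $i\le v(s)\le jA(v)/\alpha$ by \eqref{e:alpha}. So
the inclusion is an equality if $\eta$ is small, independently of $j$. Hence
$X'$ is normal and projective.

Since $\pi\cR'_j=\{v>0\}$, the ring $\cR'/\pi\cR'$ is a domain, and $Z$ is
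integral. The local ring at its generic point consists of the quotients $s/s'$
of sections of equal degree with $v(s)\ge0=v(s')$. This is the valuation ring
of $v$. The only vertical prime divisor of $X'$ is the principal divisor $Z$,
so a divisor class on $X'$ is determined by its restriction to $X_K$. The
assertions about $L'$ follow.
\end{proof}

\subsection{Comparing the two models}
Put $A':=A_{X',B'+Z}$. For primitive $s\in\cR'_j$, let $D_s\sim jL'$ be the
closure in $X'$ of the zero divisor of $s$ on $X_K$. A $j$-basis type divisor
on $X'$ is a divisor $D'=\frac1{jN_j}\sum D_{s_i}$, where $(s_i)$ is a basis of
$\cR'_j$.

\begin{prop}\label{p:compare}
For every $j$-basis type divisor $D'$ on $X'$ and every $w\in\cV$,
\[
A'(w)-\delta w(D')\ge F_j(w)-F_j(v).
\]
\end{prop}

\begin{proof}
Choose $h\in\cR_r$ with $v(h)=w(h)=0$, and put $H':=\frac1rD_h\ge0$. The
divisor $K_X+B+X_0+\frac1r\dv(h)$ is $\bQ$-linearly trivial, and its crepant
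transform on $X'$ is $K_{X'}+B'+(1-A(v))Z+H'$. Computing the log discrepancy
of $w$ on both models gives
\begin{equation}\label{e:A}
A'(w)=A(w)-A(v)+w(H').
\end{equation}
Let $(s_i)$ be the basis defining $D'$. It is orthogonal for $v$, and
$v(s_i)=0$. By (N2), $jN_jS_j(v)=-\ord\det(s_i)$ and
$jN_jS_j(w)\ge\sum w(s_i)-\ord\det(s_i)$. The function $s_i/h^{j/r}$ has
divisor $D_{s_i}-jH'$ on $X'$, so $w(s_i)=w(D_{s_i})-jw(H')$. Therefore
\begin{equation}\label{e:S}
w(D')\le S_j(w)-S_j(v)+w(H').
\end{equation}
Subtract $\delta$ times \eqref{e:S} from \eqref{e:A}, and use
$(1-\delta)w(H')\ge0$.
\end{proof}

\subsection{Bounding the stability threshold}

\begin{proof}[Proof of Theorem \ref{t:family}(1)]
For $w\in\cV$, let $S'_j(w)$ be the supremum of $w(D')$ over the $j$-basis type
divisors on $X'$. Since $F(w)\ge F(v)$, Proposition \ref{p:compare} gives
\begin{equation}\label{e:limit}
A'(w)\ge\delta\limsup_jS'_j(w).
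\end{equation}
Suppose $w\ne v$. Its center is a proper subvariety of $Z$, so $w(D_s)>0$ for
some $j$ and some primitive $s\in\cR'_j$. As $\cR'/\pi\cR'$ is a domain, $s^i$
times a basis of $\cR'_{ij}$ extends to a basis of $\cR'_{2ij}$. Thus
\[
S'_{2ij}(w)\ge\frac{N_{ij}}{N_{2ij}}\cdot\frac{w(D_s)}{2j},
\]
and the right side has a positive limit as $i\to\infty$. So $A'(w)>0$. The
generic fiber is klt, so $(X',B'+Z)$ is plt, and $(X',B')\to C$ is a family of
log Fano pairs. Lemma \ref{l:threshold} for this family, together with
\eqref{e:limit}, gives $\delta(Z,B'|_Z)\ge\delta$.
\end{proof}

\subsection{Bounding the singularities}

\begin{proof}[Proof of Theorem \ref{t:family}(2)]
Fix a rational $\epsilon>0$ with $\epsilon(2n/\delta)^n<(L_K^n)/(2\cdot n!)$,
and put $\lambda:=2nm/\delta$. Choose $m_0$ so that
\begin{equation}\label{e:count}
(\epsilon\lambda+1)(\lambda+1)^{n-1}<N_m/2\qquad\text{for }m\ge m_0.
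\end{equation}
Let $\overline Z$ be the normalization of $Z$, and $\Delta$ the different of
$B'$ on it. Let $D'$ be any $m$-basis type divisor on $X'$. By Proposition
\ref{p:compare} and admissibility, $(X',B'+Z+\delta D')$ is lc. By adjunction,
\begin{equation}\label{e:lc}
(\overline Z,\Delta+\delta D'|_{\overline Z})\ \text{ is lc.}
\end{equation}

Suppose that a prime divisor $G$ on a log resolution
$\rho\colon W\to\overline Z$ has $A_{\overline Z,\Delta}(G)\le\epsilon$. Take
coordinates $y_1,\dots,y_n$ at a general point $y\in G$, with $G=\{y_1=0\}$.
The monomial valuation $\nu$ with weights $(1/\epsilon,1,\dots,1)$ satisfies
$A_{\overline Z,\Delta}(\nu)\le n$.

Fix a primitive $s_0\in\cR'_m$ and a local equation $f_0$ of
$\lfloor\rho^*(D_{s_0}|_{\overline Z})\rfloor$ at $y$. For primitive
$s\in\cR'_m$, the function $f_s:=f_0\cdot(s/s_0)|_Z$ is a local equation of
$\lfloor\rho^*(D_s|_{\overline Z})\rfloor\ge0$. So $s\mapsto f_s$ gives a
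$\bk$-linear injection $\cR'_m/\pi\cR'_m\to\cO_{W,y}$, and
$\nu(D_s|_{\overline Z})\ge\nu(f_s)$.

The left side of \eqref{e:count} bounds the number of monomials of weight less
than $\lambda$. So the subspace on which $\nu(f_s)\ge\lambda$ has dimension
greater than $N_m/2$. Extend a basis of it to a basis of $\cR'_m/\pi\cR'_m$,
and lift to $\cR'_m$. The resulting $D'$ satisfies
\[
\delta\,\nu(D'|_{\overline Z})>\frac{\delta\lambda}{2m}=n\ge
A_{\overline Z,\Delta}(\nu),
\]
contradicting \eqref{e:lc}. So $(\overline Z,\Delta)$ is $\epsilon$-lc. By
inversion of adjunction, $(X',B'+Z)$ is plt and $Z$ is normal. Since $Z$ is
Cartier, $X'$ is regular along the regular locus of $Z$, and $\Delta=B'|_Z$.
\end{proof}

\section{Divisorial minimizer}\label{s:divisorial}

\subsection{Statement of main result}

\begin{thm}\label{t:divisorial}
There is $v_\infty\in\cV$ with $F_m(v_\infty)=\mu_m$ for infinitely many
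admissible $m$. Consequently $F(w)\ge F(v_\infty)$ for all $d$ and all
$w\in\cV_d$.
\end{thm}

The second sentence follows from the first by Theorem \ref{t:finite}, since
$F_m\to F$ pointwise.

Take $\epsilon$ and $m_0$ from Theorem \ref{t:family}. Take $\ell$ and $e$ from
(Q2), for $n$, $r$, $\epsilon$ and the volume $(L_K^n)$. We may assume
$e\ge(n+1)\ell$.

\subsection{Bounded denominators}\label{ss:denominators}

\begin{prop}\label{p:denominators}
There is an integer $M>0$ with the following property. For every admissible
$m\ge m_0$ divisible by $\ell$, there is a minimizer $v_m\in\cV$ of $F_m$ such
that $\ell MA(v_m)\in\bZ$, and $MjN_jS_j(v_m)$ is an integer valued polynomial
of degree at most $n+1$ in $j\in\{\ell,2\ell,\dots\}$.
\end{prop}

\begin{proof}
\emph{Step 1: Coordinates.}
Let $v\in\cV$ minimize $F_m$. Let $\frac1d\bZ$ be its value group, and let
$v'\in\cV_d$ extend $v$. By Theorem \ref{t:finite} and \eqref{e:basechange},
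$F_m(v')=\mu_m$ and $S_m(v')=S_m(v)$. By (N2), a basis of $V_m$ that is
orthogonal for $v$ is then orthogonal for $v'$. So $v'$ is Galois invariant on
$V_m\otimes K_d$. Taking $(m/\ell)$-th powers, we see that it is also Galois
invariant on $V_\ell\otimes K_d$. By Lemma \ref{l:descent}, there is an
$\cO$-basis $x_0,\dots,x_p$ of $\cR_\ell$ that is orthogonal for $v'$. Put
$u^*:=(v(x_i))_i\in\bQ^{p+1}$, and note that $\min_iu^*_i=0$.

Let $\cR'$, $X'$ and $Z$ be the ring, the model and the special fiber attached
to $v'$ over $\cO_d$. By Theorem \ref{t:family}(2), we may apply (Q2) to
$(Z,B'|_Z)$. Write $\cO_Z(1)$ for $-\ell(K_Z+B'|_Z)$. Restriction to the
regular locus of $Z$ gives injections
\[
\cR'_{j\ell}\otimes\bk\to H^0(Z,\cO_Z(j)).
\]
By vanishing, the dimensions of both sides are polynomials in $j\ge0$. They
agree when $j\ell L'$ is Cartier, so all these maps are isomorphisms. By
Nakayama's lemma, $\bigoplus_j\cR'_{j\ell}$ is generated by the basis
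$(\pi^{-u^*_i}x_i)$ of $\cR'_\ell$.

\medskip
\emph{Step 2: Moving the weights.}
Let $I\subset K[x_0,\dots,x_p]$ be the ideal of $X_K$. Take $u\in\bQ^{p+1}$,
and choose $b$ with $bu\in\bZ^{p+1}$. For a form $f=\sum c_ax^a$ over $K_b$, put
$u(f):=\min_a(\ord c_a+a\cdot u)$. Let $\ini_uf\in\bk[x]$ be the sum of the
terms attaining this minimum, with each Laurent series $c_a$ replaced by its
leading coefficient. Let $\ini_uI$ be the span of the $\ini_uf$ for forms
$f\in I$. Decomposing $K_b=\bigoplus\pi^{i/b}K$ shows that $I\otimes K_b$ gives
the same span. Hence the flat $\cO_b$-algebra
\[
\cR^u:=\cO_b[\pi^{-u_0}x_0,\dots,\pi^{-u_p}x_p]\subset
\bigoplus_jV_{j\ell}\otimes K_b
\]
has special fiber $\bk[x]/\ini_uI$. In particular, the Hilbert function of
$\ini_uI$ does not depend on $u$. By Step 1, $I_Z:=\ini_{u^*}I$ is the ideal
of $Z$. It is prime, contains no linear form, and is generated in degrees at
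most $e$.

Consider the hyperplanes $a\cdot u=c$ in $\bR^{p+1}$, where $c\in\bZ$ and
$a\ne0$ is an integer vector with all $|a_i|\le e$. They cut $\bR^{p+1}$ into
relatively open rational polytopes, finitely many up to translation by
$\bZ^{p+1}$. So there is an $M$, depending only on $e$ and $p=N_\ell-1$, such
that each of these cells meets $\frac1M\bZ^{p+1}$.

Let $\sigma$ be the cell containing $u^*$, and let $u\in\sigma$ be rational.
Then $\min_iu_i=0$, and $\ini_uf=\ini_{u^*}f$ for every form $f$ over $K$ of
degree at most $e$. So $\ini_uI\supseteq I_Z$, and equality holds because the
Hilbert functions agree. Thus $X^u:=\Proj\cR^u$ again has special fiber $Z$.
This fiber defines a valuation $v_u\in\cV_b$, and $v_{u^*}=v'$ for $b=d$.

Choose $i_0$ with $u_{i_0}=0$. A form $f$ of degree $j$ with
$\ini_uf\notin I_Z$ satisfies $v_u(f/x_{i_0}^j)=u(f)$. In particular
$v_u(x_i/x_{i_0})=u_i\ge0$, so $x_{i_0}$ generates $\ell L$ at the center of
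$v_u$ on $X$. Therefore
\begin{equation}\label{e:vu}
v_u(f)=u(f)\qquad\text{whenever }\ini_uf\notin I_Z.
\end{equation}

\medskip
\emph{Step 3: $S_{j\ell}(v_u)$ and $A(v_u)$ are affine functions of
$u\in\sigma$.}
Choose a set $\Lambda_j$ of monomials forming a basis of $(\bk[x]/I_Z)_j$. By
\eqref{e:vu}, it is a basis of $V_{j\ell}$ that is orthogonal for every $v_u$.
By (N2),
\begin{equation}\label{e:Su}
j\ell N_{j\ell}\,S_{j\ell}(v_u)=\sum_{x^a\in\Lambda_j}a\cdot u-
\ord\det(\Lambda_j).
\end{equation}
This basis is defined over $K$, so the same formula holds for the restriction
of $v_u$ to $K(X)$.

Reorder the coordinates so that $x_1/x_0,\dots,x_n/x_0$ is a transcendence
basis of the function field of $Z=\Proj\bk[x]/I_Z$. Consider the rational form
\[
\omega:=d\log(x_1/x_0)\wedge\dots\wedge d\log(x_n/x_0)
\]
on $X_K$. It does not change when $x_i$ is replaced by $\pi^{-u_i}x_i$. So it
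generates the relative canonical sheaf of $X^u$ at the generic point of $Z$.
View $\omega^\ell$ as a rational section of $\ell(K_X+B)=-\ell L$. The
definition of log discrepancy then gives $v_u(\omega^\ell)=-\ell A(v_u)$.

On the smooth locus of $X_K$, the twisted form $x_0\cdots x_n\,\omega$ is
regular, because locally $\omega=\sum_i(-1)^i\bigwedge_{k\ne i}d\log x_k$ with
$0\le i,k\le n$. Since $X_K$ is normal and $B\ge0$, it follows that
$J:=(x_0\cdots x_n\,\omega)^\ell$ lies in $V_{e'\ell}$, where
$e':=(n+1)\ell-1\le e$. Write $J$ as a $K$-linear combination $f$ of the
monomials in $\Lambda_{e'}$. By \eqref{e:vu},
\begin{equation}\label{e:Au}
A(v_u)=u_0+\dots+u_n-u(f)/\ell.
\end{equation}
As $\deg f\le e$, the function $u\mapsto u(f)$ is affine on $\sigma$, with
integer coefficients.

\medskip
\emph{Step 4: Conclusion.}
By Step 3, $F_m(v_u)$ is an affine function on the rational points of the
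relatively open rational polytope $\sigma$. By Theorem \ref{t:finite}, it is
minimal at $u^*$. So it is constant. Choose $u\in\sigma\cap\frac1M\bZ^{p+1}$,
and let $v_m\in\cV$ be the restriction of $v_u$. Then $F_m(v_m)=\mu_m$, and
\eqref{e:Su} and \eqref{e:Au} give the integrality statements.

Finally, $\cO_Z(j)$ has no higher cohomology for $j\ge0$, and its space of
sections is $(\bk[x]/I_Z)_j$. So $\cO_{X^u}(j)$ has no higher cohomology, and
its module of sections is $\cR^u_j$, with basis
$(\pi^{-a\cdot u}x^a)_{x^a\in\Lambda_j}$. The right side of \eqref{e:Su} is
$-\ord\det$ of this basis. By (Q5), it is a polynomial in $j$ of degree at
most $n+1$.
\end{proof}

\subsection{Existence of a divisorial minimizer}

\begin{proof}[Proof of Theorem \ref{t:divisorial}]
Let $v_m$ be as in Proposition \ref{p:denominators}, and let $j$ range over the
positive multiples of $\ell$. The polynomial $P_m(j):=jN_jS_j(v_m)$ is
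determined by its values at $j=\ell,\dots,(n+2)\ell$. By \eqref{e:alpha},
$0\le S_j(v_m)\le A(v_m)/\alpha$. So the coefficients of $P_m$ are bounded by a
fixed multiple of $A(v_m)$. Since $jN_j$ is a polynomial of degree $n+1$, there
is a constant $c$, independent of $m$ and $j$, with
\[
|S_j(v_m)-S(v_m)|\le cA(v_m)/j.
\]

We claim that $A(v_m)$ is bounded. Choose $\delta<\delta'<\delta^*$. Fix $j$ so
large that it is admissible for $\delta'$ and $\delta/\delta'+2c/j<1$. By
Theorem \ref{t:finite} for $\delta'$, there is $\mu'\in\bR$ with
$A-\delta'S_j\ge\mu'$ on $\cV$. We also have
$F_m(v_m)\le F_m(\ord_{X_0})=0$. So for $m\ge j$,
\[
A(v_m)\le\delta S_m(v_m)\le\delta S_j(v_m)+\frac{2c}jA(v_m)
\le\Big(\frac\delta{\delta'}+\frac{2c}j\Big)A(v_m)-\frac{\delta\mu'}{\delta'},
\]
which proves the claim.

The integers $\ell MA(v_m)$ and $MP_m(\ell),\dots,MP_m((n+2)\ell)$ are therefore
bounded. So the pair $(A(v_m),P_m)$ is constant on an infinite set of indices
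$m$. Let $v_\infty$ be any one of the corresponding valuations. Then
$F_m(v_\infty)=F_m(v_m)=\mu_m$ for every $m$ in this set.
\end{proof}

\begin{cor}\label{c:family}
Let $v=\frac1d\ord_E$ be any minimizer of $F$ on $\cV$. Then
$(X_K,B_K)\times_KK_d$ extends to a family of log Fano pairs $(X',B')$ over
$\cO_d$ such that $\ord_{X'_0}$ restricts to $\ord_E$ and
$\delta(X'_0,B'_0)\ge\delta$.
\end{cor}

\begin{proof}
Let $v'\in\cV_d$ extend $v$. It has value group $\frac1d\bZ$. By
\eqref{e:basechange} and Theorem \ref{t:divisorial}, $v'$ minimizes $F$ on
$\cV_d$ and $F(v')=F(v_\infty)$. Along the infinite set of indices in that
theorem,
\[
F_m(v')-\mu_m=F_m(v')-F_m(v_\infty)\longrightarrow0.
\]
So $dv'$ satisfies Setup \ref{setup} over $\cO_d$. Apply Proposition
\ref{p:model} and Theorem \ref{t:family}(1).
\end{proof}

\subsection{Proof of main results}\label{ss:proofs}
We no longer assume that $\cO$ is complete.

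\begin{proof}[Proof of Theorem \ref{t:main}]
By Theorem \ref{t:divisorial} and Section \ref{ss:basechange}, the minimum
\[
\mu(\delta):=\min_{v\in\cV}\big(A(v)-\delta S(v)\big)\le0
\]
exists for $0<\delta<\delta^*$. It is concave in $\delta$, hence continuous. By
Lemma \ref{l:threshold}, for every $\tau\ge0$,
\begin{equation}\label{e:dual}
\delta\le\delta_\tau\iff\mu(\delta)\ge-\tau.
\end{equation}
Since $0<\delta_t<\delta^*$, it follows that $\mu(\delta_t)=-t$. So some
$v\in\cV$ satisfies $A(v)+t=\delta_tS(v)$. This forces $S(v)>0$, so $v$
computes $\delta_t$, which proves (1). Moreover
\[
\delta(X_0,B_0)=\delta_0\le\frac{A(v)}{S(v)}<\delta_t.
\]

Now let $\ord_E$ be any divisorial valuation computing $\delta_t$. Choose
$\delta_t<\delta'<\delta^*$ and put $\tau:=-\mu(\delta')$. By \eqref{e:dual}, a
valuation $w$ with $w(\pi)=0$ has $A(w)/S(w)\ge\delta_\tau\ge\delta'>\delta_t$.
So $d:=\ord_E(\pi)$ is positive, and $\frac1d\ord_E$ minimizes $A-\delta_tS$ on
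$\cV$. Corollary \ref{c:family}, applied over $\widehat\cO$ with
$\delta=\delta_t$, gives (2).

The last assertion holds because $\delta_t\to\delta(X_0,B_0)$ as $t\to0^+$, by
Lemma \ref{l:threshold}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main} and Theorem \ref{t:proper}]
By (Q4) and \cite{LX14} (see \cite[Corollary 2.50]{Xu25} for pairs), after
extending the DVR we may assume that $\cO=\bk[\![\pi]\!]$ with $\bk$
algebraically closed, and that $(X_K,B_K)$ extends to a family of log Fano
pairs. For each $0<\delta<\delta^*$, Theorem \ref{t:divisorial} and Corollary
\ref{c:family} give a family $(X',B')$ with $\delta(X'_0,B'_0)\ge\delta$.

For $\delta\ge\delta^*/2$ these special fibers are bounded \cite{Jia20,XZ21}.
The function $\min\{1,\delta(\cdot)\}$ is constructible and lower
semicontinuous in families \cite{BLX22}. So on these fibers it takes finitely
many values, each at most $\delta^*$. For $\delta$ close to $\delta^*$ we get
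$\min\{1,\delta(X'_0,B'_0)\}=\delta^*$. A log Fano pair is K-semistable exactly
when its stability threshold is at least $1$ \cite{FO18,BJ20}, so Theorem
\ref{t:proper} is the case $\delta^*=1$.
\end{proof}

\end{document}
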